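\documentclass[11pt, reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}

\title{On tilings of the integers by polynomial values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all integer-valued polynomials whose values tile the integers by translation. In particular, the $k$-th powers tile for every $k\geq 3$, which settles a question of Sekanina for all exponents. The main step is a power-saving bound for the number of $t$ such that $f(t)-c$ is a difference of two values of $f$.
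\end{abstract}

\maketitle

\section{Introduction}

A set $S\subset\Z$ is said to \emph{tile} $\Z$ if there is a set $A\subset \Z$, called a \emph{complement} of $S$, such that every integer has exactly one representation
\begin{equation}
a+s\qquad (a\in A,\ s\in S).
\end{equation}
Equivalently, $A+S=\Z$ and no two distinct elements of $A$ differ by an element of $S-S$. We are concerned with the sets $S=f(\Z)$ and $S=f(\N)$, where $\N=\{1,2,\ldots\}$ and $f\in\Q[x]$ is \emph{integer-valued}, that is, $f(\Z)\subset\Z$. If $f$ has degree one then clearly $f(\Z)$ tiles and $f(\N)$ does not.

In 1959 Sekanina~\cite{Sekanina} showed that the squares do not tile $\Z$, and asked what happens for higher powers. Erd\H{o}s and Graham~\cite{ErdosGraham} later asked whether the values of any polynomial of degree at least two can tile $\Z$, and expected that they cannot. Their question is Problem 477 in Bloom's list~\cite{Bloom}.

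That expectation was refuted in 2026, in unrefereed and AI-assisted work reported in connection with~\cite{Bloom}. There a greedy construction is combined with known bounds for sums and differences of three powers to produce complements for certain pure powers, such as the thirteenth powers. It was also observed there that the obstruction for squares extends to other quadratics. To our knowledge the positive results are confined to monomials of degree at least five. This leaves the cubes, the fourth powers and all other polynomials of degree at least three.

In this paper we answer the question for every polynomial.

\begin{theorem}\label{theo:main}
Let $f$ be an integer-valued polynomial of degree $d\geq 2$.
\begin{enumerate}
\item The set $f(\Z)$ tiles $\Z$ if and only if there is no integer $m$ for which the polynomial $f(m+x)-f(m-x)$ has degree exactly one.
\item The set $f(\N)$ tiles $\Z$ if and only if $d\geq 3$.
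\end{enumerate}
\end{theorem}

Thus $f(\Z)$ fails to tile precisely when some integer shift of $f$ is an even polynomial plus a non-zero linear term. This happens for every quadratic, for some polynomials of each larger even degree, and never in odd degree. For example, the values on $\Z$ of $x^4$ and of $x^4+x^3$ tile, while those of $x^4+x$ do not. The values of $x^2(x-1)^2+x$ tile, even though every odd number is a difference of two of them.

To build a complement one translate at a time, we must be able to cover a new integer without meeting the translates already placed. This leads to the equation
\begin{equation}\label{eq:main}
f(t)+f(u)=f(v)+c,
\end{equation}
where $c$ is a fixed integer. We need values of $t$ for which it has no solution $(u,v)$ of any size. Write $f(x)=a_dx^d+a_{d-1}x^{d-1}+\cdots+a_0$ and put
\begin{equation}
\beta=-\frac{2a_{d-1}}{da_d}.
\end{equation}
We call an integer solution of~\eqref{eq:main} \emph{trivial} if one of the following holds:
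\begin{enumerate}[label=(\roman*)]
\item $f(u)=c$;
\item $t+u=\beta$, and the polynomial $f(x)+f(\beta-x)$ is constant;
\item $u+v=\beta$, and the polynomial $f(x)-f(\beta-x)$ has degree one.
\end{enumerate}
Let $E_f(X;c)$ be the number of integers $t$ with $|t|\leq X$ which occur in a non-trivial solution $(t,u,v)\in\Z^3$. Theorem~\ref{theo:main} will be deduced from the following estimate.

\begin{theorem}\label{theo:general}
Fix an integer-valued polynomial $f$ of degree $d\geq 3$ and an integer $c$. For every $\epsilon>0$ we have
\begin{equation}
E_f(X;c)\ll_{f,c,\epsilon}X^{14/15+\epsilon}.
\end{equation}
\end{theorem}

Each kind of trivial solution has to be excluded. The first two arise from the lines $v=t$ and $t+u=\beta$. For the third, take $f(x)=x^4+x$ and $c=0$, when every $t$ gives a solution with $v=-u=f(t)/2$. The exponent $14/15$ is surely not optimal, but it cannot be replaced by anything below $1/2$, in view of the classical identity
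\[
(-6s^2)^3+(6s^3+1)^3=(6s^3-1)^3+2.
\]

One ingredient of the proof is a bound for a general class of affine surfaces. Given $F\in\Z[x_1,x_2,x_3]$, let $N_F(B)$ count the integer zeros of $F$ with $\max_i|x_i|\leq B$ which lie on no rational line contained in the surface $F=0$.

\begin{theorem}\label{theo:surface}
Fix $F\in\Z[x_1,x_2,x_3]$ of degree $d\geq 3$, and suppose that its homogeneous part of degree $d$ is non-singular. Then $N_F(B)\ll_{F,\epsilon}B^{\theta_d+\epsilon}$ for every $\epsilon>0$, where
\[
\theta_3=\frac78,\qquad\text{and}\qquad \theta_d=\frac12+\frac{9(d-2)}{4d^2}\leq\frac{25}{32}\quad\text{for } d\geq 4.
\]
\end{theorem}

Heath-Brown~\cite[Theorem 1]{HBthree} obtained the exponent $9/10$ when $F$ is a non-singular form minus a non-zero constant. Salberger's method~\cite{Salberger} applies to general surfaces, uniformly in the coefficients, but its exponent $2/\sqrt d$ is less than one only when $d\geq 5$. What matters for us is that Theorem~\ref{theo:surface} allows arbitrary lower order terms and saves a power of $B$ when $d=3$ or $4$.

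\subsection{Applications}
If $k\geq 3$ then $(m+x)^k-(m-x)^k$ is either zero or of degree at least three. Theorem~\ref{theo:main} therefore answers Sekanina's question, whichever convention is adopted for the set of powers.

\begin{corollary}[Perfect powers]
For every $k\geq 3$, each of the sets
\[
\{n^k:n\in\Z\},\qquad \{n^k:n\geq 0\},\qquad \{n^k:n\geq 1\}
\]
tiles $\Z$.
\end{corollary}

The power saving in Theorem~\ref{theo:general} also allows the variable to be restricted to a thin set.

\begin{corollary}[Thin sets of arguments]\label{cor:thin}
Let $f$ be an integer-valued polynomial of degree at least three, and let $\mathcal T\subset\N$. Suppose there is an $\alpha>14/15$ such that $\#(\mathcal T\cap[1,X])\geq X^{\alpha}$ for arbitrarily large $X$. Then $f(\mathcal T)$ tiles $\Z$. Indeed, any finite collection of disjoint translates of $f(\mathcal T)$ extends to a tiling.
\end{corollary}

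For instance, the cubes of the primes tile $\Z$.

\subsection{Deducing Theorem~\ref{theo:main} from Theorem~\ref{theo:general}}
We use the greedy construction from the work mentioned above~\cite{Bloom}, with the option of confining the translates to a given set $\mathcal R\subset\Z$. Call a finite set $A\subset\mathcal R$ a \emph{packing} if the sets $a+S$ with $a\in A$ are pairwise disjoint.

\begin{lemma}\label{lemma:greedy}
Suppose that for every packing $A$ and every integer $n\notin A+S$ there is an $s\in S$ such that $n-s\in\mathcal R$ and
\[
n-s-a\notin S-S\qquad\text{for all } a\in A.
\]
Then every packing, including the empty one, is contained in a complement of $S$.
\end{lemma}

\begin{proof}
Run through the integers $n$ in the order $0,1,-1,2,\ldots$. Whenever $n$ is not covered by the current packing $A$, adjoin $n-s$ to $A$, with $s$ as in the hypothesis. The result is a packing which covers $n$. The union of these nested packings is a complement.
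\end{proof}

Suppose that $S$ is a set of values of $f$. Let $A$ be a packing, let $n\notin A+S$ and $a\in A$, and put $c=n-a$. Then $c\notin S$, and the relation
\begin{equation}\label{eq:clash}
n-f(t)-a=f(u)-f(v)
\end{equation}
is the same as~\eqref{eq:main}.

\begin{proof}[Proof of Corollary~\ref{cor:thin}]
Take $S=f(\mathcal T)$ and $\mathcal R=\Z$, and consider solutions of~\eqref{eq:clash} with $t,u,v\in\mathcal T$. None is of type (i), because $c\notin S$. Type (ii) forces $0<t<\beta$. Type (iii) leaves finitely many pairs $(u,v)$, and so finitely many $t$. By Theorem~\ref{theo:general}, only $O_{f,A,n,\epsilon}(X^{14/15+\epsilon})$ elements $t\leq X$ of $\mathcal T$ satisfy~\eqref{eq:clash} for some $a\in A$ and $u,v\in\mathcal T$. For a suitable large $X$ this does not exhaust $\mathcal T\cap[1,X]$, and Lemma~\ref{lemma:greedy} applies with $s=f(t)$ for any remaining $t$.
\end{proof}

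\begin{proof}[Proof of Theorem~\ref{theo:main}(1)]
Let $S=f(\Z)$. Since $d\geq 2$, this set has density zero, so any complement is infinite. Suppose that $f(m+x)-f(m-x)$ has degree one for some $m\in\Z$. Being odd in $x$, it equals $\ell x$ for a non-zero integer $\ell$. Then $\ell\Z\subset S-S$, so a complement has at most $|\ell|$ elements. Hence $S$ does not tile.

Now suppose that there is no such $m$. For a quadratic we have $f(m+x)-f(m-x)=2f'(m)x$, so necessarily $d\geq 3$. When $c\notin S$, equation~\eqref{eq:main} has no solution of type (i). Nor has it a solution of type (ii): in that case $\beta\in\Z$ and
\[
c=f(t)+f(\beta-t)-f(v)=f(\beta-v)\in S.
\]
If $\beta\notin\Z$, or if $f(x)-f(\beta-x)$ does not have degree one, there are no solutions of type (iii) either. Theorem~\ref{theo:general} then verifies the hypothesis of Lemma~\ref{lemma:greedy} with $\mathcal R=\Z$.

In the remaining case $\beta\in\Z$ and
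\[
f(x)-f(\beta-x)=\lambda(2x-\beta)
\]
for some $\lambda\neq 0$. Here $\beta$ is odd, since otherwise we could take $m=\beta/2$. Setting $x=(\beta+1)/2$ shows that $\lambda\in\Z$, and so
\begin{equation}\label{eq:parity}
f(x)-f(\beta-x)\equiv\lambda\pmod{2|\lambda|}\qquad\text{for all }x\in\Z.
\end{equation}
Let $\mathcal R=\{0,1,\ldots,|\lambda|-1\}+2\lambda\Z$. If the difference of two integers is congruent to $\lambda$ modulo $2|\lambda|$, then exactly one of them lies in $\mathcal R$.

Let $A\subset\mathcal R$ be a packing and let $n\notin A+S$. By~\eqref{eq:parity}, exactly one of $n-f(t)$ and $n-f(\beta-t)$ lies in $\mathcal R$. Thus $n-f(t)\in\mathcal R$ for $X+O_f(1)$ integers $|t|\leq X$. For such $t$, a solution of~\eqref{eq:clash} of type (iii) would make the difference of the elements $n-f(t)$ and $a$ of $\mathcal R$ congruent to $\lambda$, which is impossible. Theorem~\ref{theo:general} shows that non-trivial solutions eliminate only $o(X)$ of these $t$, and Lemma~\ref{lemma:greedy} again applies.
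\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}(2)]
For $d\geq 3$ this is the case $\mathcal T=\N$ of Corollary~\ref{cor:thin}. Let $d=2$ and $S=f(\N)$. Replacing $f$ by $-f$ if necessary, we assume $a_2>0$. Both $2a_2$ and $2a_1$ are integers, so we may write $4a_2=gq$ and $2a_1=gb$ with integers $g,q\geq 1$ and $b$ such that $(b,q)=1$. The identity
\[
f(u+2h)-f(u)=gh\big(q(u+h)+b\big)
\]
shows that
\begin{equation}\label{eq:quaddiff}
ghk\in S-S\quad\text{whenever}\quad h\geq 1,\quad k\equiv b\ (\mathrm{mod}\ q),\quad k\geq q(h+1)+b.
\end{equation}

Suppose that $S$ has a complement, which must be infinite. Let $P$ be the product of the integers in $[1,q]$ that are coprime to $q$, and let $A$ be an infinite subset of the complement lying in a single class modulo $gP$. Fix distinct $n_0,\ldots,n_\omega\in A$, where $\omega$ is the number of primes dividing $q$. Choose $e\geq 1$ such that $p^{e}\nmid n_i-n_j$ for all primes $p\mid q$ and all $i\neq j$.

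Let $n$ be any other element of $A$. For each prime $p\mid q$ there is at most one $i$ with $p^e\mid n-n_i$. Hence there is an $i$ such that $p^e\nmid n-n_i$ for every prime $p\mid q$. We may then write $|n-n_i|=gwy$, where $w\mid q^e$, $(y,q)=1$ and $P\mid y$. Choose $r\in[1,q]$, coprime to $q$, with $rb\equiv y\pmod q$. Since $r\mid y$, we have $|n-n_i|=ghk$ with
\[
h=wr\leq q^{e+1},\qquad k=y/r\equiv b\pmod q.
\]
If $|n|$ is large enough then~\eqref{eq:quaddiff} gives $|n-n_i|\in S-S$, a contradiction.
\end{proof}

\section{Proof outline of Theorem~\ref{theo:general}}\label{section:outline}

In a solution of~\eqref{eq:main} with $|t|\leq X$, the variables $u$ and $v$ can be much larger than $X$. For cubics they can have order $X^{3/2}$, so a direct application of Theorem~\ref{theo:surface} gives nothing. We choose a parameter $Y$ slightly larger than $X$, and call a solution \emph{small} if $\max\{|u|,|v|\}\leq Y$ and \emph{large} otherwise.

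\subsection{Small solutions and the determinant method}
Small solutions are counted by Theorem~\ref{theo:surface}, together with a description of the rational lines on the surface~\eqref{eq:main}.

To prove Theorem~\ref{theo:surface} we use the real-variable determinant method of Bombieri and Pila~\cite{BombieriPila}, in the manner of Heath-Brown~\cite{HBthree}. An integer point of size $B$ on a fixed affine surface lies within $O(1/B)$ of the curve at infinity. We therefore only need to subdivide this curve, rather than the whole surface. Where Heath-Brown works with forms of small degree, we use all polynomials of a large degree modulo $F$, and find that about $B^{9/(4d)}$ arcs suffice. The points near each arc lie on $O(1)$ curves, to which we apply the following result~\cite[Theorem A]{Pila}.

\begin{prop}[Pila]\label{prop:pila}
An irreducible curve of degree $e$ in $\mathbb A^3_{\overline{\Q}}$ contains $O_{e,\epsilon}(L^{1/e+\epsilon})$ integer points with all coordinates of modulus at most $L$, for any $L\geq 1$.
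\end{prop}

Taking $L=B$ would be too wasteful when $d\leq 4$. However, the points near one arc lie in a very thin box, and lattice reduction usually moves them into a much smaller cube. This idea appears in work of Elkies~\cite{Elkies} and Heath-Brown~\cite{HBsquarefree}. We bound the number of exceptional arcs by a collinearity argument of the kind used for rational points near curves by Huxley~\cite{Huxley}.

\subsection{Large solutions and plane curves}
In a large solution one of $v-u$ and $v+u$ is small compared with $X$. We fix its value $h$ and are left with a plane curve. When $h=v-u$, we also know that $f(t)\equiv c\pmod{|h|}$, and we count separately in each admissible residue class. Up to a factor $X^\epsilon$, the classes contain only $X$ values of $t$ in total as $h$ varies, so any saving within a class is a saving overall. This device goes back to Hooley~\cite{Hooley}. It was used for equal sums of polynomial values by Browning~\cite{Browning} and McGrath~\cite{McGrath}, who obtain the saving from a sieve. We obtain it from the following estimate.

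\begin{prop}[Browning, Heath-Brown]\label{prop:box}
Let $P\in\Z[t,u]$ be irreducible over $\Q$, of total degree at most $D$ and of degree $e\geq 1$ in $u$. If $2\leq T\leq U$, then $P$ has $O_{D,\epsilon}(U^{\epsilon}T^{1/e})$ integer zeros with $|t|\leq T$ and $|u|\leq U$.
\end{prop}

Indeed, \cite[Theorem 1]{BrowningHB}, in the affine form recorded in~\cite[\S3]{CastilloDietmann}, gives the bound
\[
O_{D,\epsilon}\big(U^\epsilon\exp(\log T\log U/\log W)\big),
\]
where $W$ is the largest value of $T^iU^j$ over the monomials $t^iu^j$ of $P$. In our situation $W\geq U^e$.

When $h=v+u$, which only arises for even $d$, there is no congruence condition. Here the exponent $25/32$ in Theorem~\ref{theo:surface} lets us take $Y$ large enough to manage without one. The single value $h=\beta$ needs separate attention, and is the source of the exceptions in Theorem~\ref{theo:main}(1).

\subsection{Some basic facts about curves and lattices}
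We shall use the following standard facts.
\begin{enumerate}[label=(\alph*)]
\item If $g_1$ and $g_2$ are complex polynomials of coprime positive degrees $m$ and $n$, then $g_1(u)-g_2(t)$ is irreducible over $\mathbb C$. To see this, give $u$ weight $n$ and $t$ weight $m$. The part of highest weight has the shape $b_1u^m-b_2t^n$ with $b_1b_2\neq 0$, and is irreducible.
\item Every lattice in $\R^3$ has a basis $\mathbf b_1,\mathbf b_2,\mathbf b_3$ such that $|n_i||\mathbf b_i|\ll|\sum_j n_j\mathbf b_j|$ for all integers $n_1,n_2,n_3$ and each $i$, with an absolute implied constant. See~\cite[Lemma 5]{Davenport}.
\item If $g$ is a real $C^2$ function on an interval and $|g''|\geq\kappa>0$ there, then the set where $|g|\leq\Delta$ is a union of at most two intervals, each of length at most $4\sqrt{\Delta/\kappa}$. The first assertion follows from convexity, and the second from taking a second difference.
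\end{enumerate}

\section{Notation}

We write $U\ll V$ or $U=O(V)$ to mean that $|U|\leq CV$ for a constant $C$. In Section~\ref{section:surface} such constants may depend on $F$ and $\epsilon$, and in Sections~\ref{section:small}--\ref{section:final} they may depend on $f$, $c$ and $\epsilon$. The parameters $B$ and $X$ are assumed large in terms of these data. The value of the small positive number $\epsilon$ need not be the same at each appearance. For a vector $\bx$ we put $|\bx|=\max_i|x_i|$, and $F_j$ denotes the homogeneous part of $F$ of degree $j$. A line is \emph{rational} if it is defined over $\Q$. Any line through two integer points is rational.

\section{Proof of Theorem~\ref{theo:surface}}\label{section:surface}

Since $F_d$ is a non-singular ternary form, it is absolutely irreducible, and hence so is $F$. By dyadic subdivision it suffices to count the points with $B/2<|\bx|\leq B$. After permuting the variables we may suppose that $|\bx|=|x_3|$.

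\subsection{Coordinates near infinity}
Put $y_1=x_1/x_3$, $y_2=x_2/x_3$ and $w=1/x_3$. Then $(y_1,y_2)\in[-1,1]^2$, $|w|\leq 2/B$, and
\[
G(y_1,y_2,w):=\sum_{j=0}^{d}w^{d-j}F_j(y_1,y_2,1)=0.
\]
Let $(y_1^*,y_2^*)\in[-1,1]^2$ be a zero of $G(y_1,y_2,0)=F_d(y_1,y_2,1)$. By non-singularity and Euler's identity, one of $\partial G/\partial y_1$ and $\partial G/\partial y_2$ is non-zero at $(y_1^*,y_2^*,0)$. Suppose it is the second, the other case being symmetric. The implicit function theorem provides $\rho>0$ and a bounded holomorphic function $\psi(s,w)$ on the polydisc $|s-y_1^*|<4\rho$, $|w|<4\rho$, real for real arguments, such that $G(s,\psi(s,w),w)=0$. Moreover, all zeros of $G$ in some neighbourhood of $(y_1^*,y_2^*,0)$ satisfy $y_2=\psi(y_1,w)$ and $|y_1-y_1^*|\leq\rho$.

By compactness, a fixed finite collection of these neighbourhoods contains all zeros of $G$ in $[-1,1]^2\times[-2/B,2/B]$ once $B$ is large. We may therefore work with just one of them. Put
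\[
I=[y_1^*-\rho,\,y_1^*+\rho],\qquad I'=[y_1^*-2\rho,\,y_1^*+2\rho],\qquad \phi(s)=\psi(s,0).
\]
Our task is to bound the size of the set $\mathcal X$ of points counted by $N_F(B)$ that have the form
\begin{equation}\label{eq:chart}
\bx=x_3\,(s,\psi(s,w),1),\qquad s\in I,\quad w=1/x_3,\quad B/2<|x_3|\leq B.
\end{equation}

\begin{lemma}\label{lemma:flex}
The set $Z$ of zeros of $\phi''$ in $I'$ is finite. If $0<r\leq 1$, then $|\phi''(s)|\gg r^{d-2}$ for every $s\in I'$ whose distance from each point of $Z$ is at least $r$.
\end{lemma}

\begin{proof}
As $\phi$ is analytic and $I'$ is compact, it is enough to show that $\phi''$ does not vanish to order $d-1$ or more at any $s_0\in I'$. If it did, the linear function $\Lambda$ tangent to $\phi$ at $s_0$ would satisfy
\[
F_d(s,\Lambda(s),1)=F_d(s,\Lambda(s),1)-F_d(s,\phi(s),1)=O(|s-s_0|^{d+1}).
\]
The left side is a polynomial of degree at most $d$, and so would vanish identically. Then $F_d$ would have a linear factor, which is impossible.
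\end{proof}

Fix $\mu$ with $9/(4d)<\mu<1$, and let $M=B^\mu$. Implied constants may depend on $\mu$, which will be chosen in terms of $d$ and $\epsilon$. Cover $I$ by $O(M)$ consecutive intervals $J=[s_J,s_J+1/M]$ with $s_J\in I$. Let $\mathcal X_J$ consist of the points of $\mathcal X$ with $s\in J$, and for such a point write $\sigma=s-s_J$.

\subsection{The auxiliary polynomials}

\begin{lemma}\label{lemma:det}
There is an integer $k$, depending only on $d$ and $\mu$, with the following property. For each $J$ there is a polynomial $P_J\in\Q[x_1,x_2,x_3]$ of degree at most $k$, not divisible by $F$, which vanishes on $\mathcal X_J$.
\end{lemma}

\begin{proof}
Let $k\geq d$. The space of polynomials of degree at most $k$, modulo multiples of $F$, has dimension
\[
R=\binom{k+3}{3}-\binom{k-d+3}{3}=\frac{dk^2}{2}+O_d(k).
\]
Choose monomials $m_1,\ldots,m_R$ which give a basis. It suffices to show that
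\[
\Delta=\det\big(m_j(\bx^{(i)})\big)_{i,j\leq R}
\]
vanishes for all $\bx^{(1)},\ldots,\bx^{(R)}\in\mathcal X_J$. For then the matrix formed from all points of $\mathcal X_J$ has rank less than $R$, and some non-trivial rational combination of the $m_j$ vanishes on $\mathcal X_J$.

If $m_j=x_1^{e_1}x_2^{e_2}x_3^{e_3}$, then~\eqref{eq:chart} gives $m_j(\bx)=x_3^kg_j(\sigma,w)$, where
\[
g_j(\sigma,w)=(s_J+\sigma)^{e_1}\,\psi(s_J+\sigma,w)^{e_2}\,w^{k-e_1-e_2-e_3}.
\]
This function is holomorphic and $O_k(1)$ for $|\sigma|,|w|\leq\rho$. By Cauchy's estimate,
\[
g_j(\sigma,w)=\sum_{a,b\geq 0}c_j(a,b)\sigma^aw^b\qquad\text{with}\qquad c_j(a,b)\ll_k\rho^{-a-b},
\]
uniformly in $J$. Expanding by columns, we obtain
\[
\det\big(g_j(\sigma_i,w_i)\big)=\sum_{(a_1,b_1),\ldots,(a_R,b_R)}\ \prod_{j=1}^{R}c_j(a_j,b_j)\cdot\det\big(\sigma_i^{a_j}w_i^{b_j}\big),
\]
and only terms in which the $R$ pairs are distinct contribute.

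Fix $\kappa<1$ with $\tfrac23\kappa\sqrt{d\mu}>1$, as we may since $\mu>9/(4d)$. For large $B$ we have $|\sigma_i|/\rho\leq\frac12B^{-\kappa\mu}$ and $|w_i|/\rho\leq\frac12B^{-\kappa}$. Summing the geometric series gives
\[
\Delta\ll_k B^{kR-\kappa\Sigma},
\]
where $\Sigma$ is the least possible sum of the weights $\mu a+b$ of $R$ distinct pairs $(a,b)$.

The unit squares $[a,a+1]\times[b,b+1]$ attached to the pairs of weight at most $W$ lie in a triangle of area $(W+2)^2/(2\mu)$. Hence the $j$-th smallest weight is at least $\sqrt{2\mu j}-2$, and
\[
\Sigma\geq\tfrac23\sqrt{2\mu}\,R^{3/2}-2R=R\Big(\tfrac23k\sqrt{d\mu}+O_d(1)\Big).
\]
We can therefore fix $k$ so that $\kappa\Sigma>kR$. Then $|\Delta|<1$ for large $B$. Since $\Delta$ is an integer, it vanishes.
\end{proof}

\subsection{Counting the points near one arc}
Define a norm on $\R^3$ by
\[
\|\bz\|_J=\max\Big\{\frac{|z_3|}{M},\ |z_1-s_Jz_3|,\ M\big|z_2-\phi(s_J)z_3-\phi'(s_J)(z_1-s_Jz_3)\big|\Big\},
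\]
and let $\lambda_J$ be its minimum on $\Z^3\setminus\{\mathbf 0\}$. The unit ball has volume $8$, so $\lambda_J\leq 1$ by Minkowski's theorem. A non-zero integer vector with $z_3=0$ has norm at least $1$, and one with $z_3\neq 0$ has norm at least $1/M$. Thus
\begin{equation}\label{eq:lambdarange}
1/M\leq\lambda_J\leq 1.
\end{equation}

\begin{lemma}\label{lemma:onearc}
For each $J$ we have
\[
\#\mathcal X_J\ll B^\epsilon\Big(\frac{B}{M\lambda_J}\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\bx\in\mathcal X_J$. Then $x_1-s_Jx_3=\sigma x_3\ll B/M$. Since $\sigma,w\ll 1/M$ and $wx_3=1$, Taylor's theorem gives
\[
x_2=\phi(s_J)x_3+\phi'(s_J)(x_1-s_Jx_3)+\frac{\partial\psi}{\partial w}(s_J,0)+O(B/M^2).
\]
The third term on the right does not depend on $\bx$. It follows that $\|\bx-\bx'\|_J\ll B/M$ for all $\bx,\bx'\in\mathcal X_J$.

Apply fact (b) to the image of $\Z^3$ under the three linear forms defining $\|\cdot\|_J$. We obtain a basis of $\Z^3$ in which each difference $\bx-\bx'$ has coordinates $O(L)$, where $L=B/(M\lambda_J)$. Note that $1\leq L\leq B$. Thus an affine automorphism of $\Z^3$ takes $\mathcal X_J$ into a cube of side $O(L)$ centred at the origin. Such a map preserves the degrees of curves.

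By Lemma~\ref{lemma:det} and B\'ezout's theorem, $\mathcal X_J$ lies on at most $dk$ irreducible curves in the surface $F=0$, each of degree at most $dk$. A rational line in the surface contains no point of $\mathcal X$, by definition, and any other line contains at most one. Each remaining curve contributes $O(L^{1/2+\epsilon})$ by Proposition~\ref{prop:pila}.
\end{proof}

\subsection{The distribution of the minima}
We shall see that a small value of $\lambda_J$ produces a rational point close to the graph of $\phi$. The next lemma shows that such points are confined to a small part of the graph. Put $C_1=1+\max_{I'}|\phi''|$.

\begin{lemma}\label{lemma:near}
There is a constant $0<\eta_0<\min\{1,\rho\}$ for which the following holds. Let $Q\geq 1$, $0<\eta\leq\eta_0$ and $\delta=\eta/Q$. Let $\mathcal P$ be the set of points $(\xi,\zeta)=(z_1/z_3,z_2/z_3)$ with
\[
\bz\in\Z^3,\qquad Q\leq z_3<2Q,\qquad \xi\in I',\qquad |\zeta-\phi(\xi)|\leq C_1\delta^2.
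\]
Then the first coordinates of the points of $\mathcal P$ can be covered by $O(\eta^{2/d}/\delta)$ intervals of length $\delta$.
\end{lemma}

\begin{proof}
Let $\ell=\eta_0/Q$, so that $\delta\leq\ell$. Consider three points of $\mathcal P$ whose first coordinates lie in a subinterval of $I'$ of length at most $\ell$, with left endpoint $s_0$. Each of them satisfies
\[
|\xi-s_0|\leq\ell,\qquad |\zeta-\phi(s_0)-\phi'(s_0)(\xi-s_0)|\leq 2C_1\ell^2.
\]
The determinant of the three corresponding vectors $\bz$ is therefore at most $96C_1Q^3\ell^3=96C_1\eta_0^3$ in modulus. We fix $\eta_0$ so that this is less than $1$, and then the three points are collinear. Cutting $I'$ into $O(Q)$ such subintervals, we conclude that $\mathcal P$ lies on $O(Q)$ lines.

Put $r=\eta^{2/d}$, and note that $\delta\leq r\leq 1$. The points of $I'$ at distance less than $r$ from $Z$ can be covered by $O(r/\delta)$ intervals of length $\delta$. The rest of $I'$ is a union of $O(1)$ intervals, on which $|\phi''|\gg r^{d-2}$ by Lemma~\ref{lemma:flex}.

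A vertical line supplies only one value of $\xi$. On a line $\zeta=\Lambda(\xi)$, the points of $\mathcal P$ satisfy $|\phi(\xi)-\Lambda(\xi)|\leq C_1\delta^2$. By fact (c), the solutions of this inequality in the rest of $I'$ form $O(1)$ intervals of length $O(\delta r^{-(d-2)/2})$. They can be covered by $O(r^{-(d-2)/2})$ intervals of length $\delta$. The total number of intervals used is
\[
\ll\frac{r}{\delta}+Qr^{-(d-2)/2}=\frac{\eta^{2/d}}{\delta}+\frac{\eta^{1-(d-2)/d}}{\delta}=\frac{2\eta^{2/d}}{\delta}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lemma:minima}
For $1/M\leq\eta\leq 1$ we have
\[
\#\{J:\lambda_J\leq\eta\}\ll M\eta^{2/d}\log B.
\]
\end{lemma}

\begin{proof}
There are $O(M)$ intervals in all, so we may suppose that $\eta\leq\eta_0$. If $\lambda_J\leq\eta$, choose a non-zero $\bz\in\Z^3$ with $\|\bz\|_J\leq\eta$. As $\eta<1$ we have $z_3\neq 0$, and we may take $z_3>0$. Then $Q\leq z_3<2Q$ for some power of two $Q$ with $1\leq Q\leq\eta M$. There are $O(\log B)$ possibilities for $Q$, and we fix one.

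Put $\delta=\eta/Q$, so that $1/M\leq\delta\leq\rho$. The point $(\xi,\zeta)=(z_1/z_3,z_2/z_3)$ satisfies
\[
|\xi-s_J|\leq\delta,\qquad |\zeta-\phi(s_J)-\phi'(s_J)(\xi-s_J)|\leq\delta/M\leq\delta^2.
\]
Hence $\xi\in I'$ and $|\zeta-\phi(\xi)|\leq C_1\delta^2$. By Lemma~\ref{lemma:near}, $s_J$ lies in one of $O(\eta^{2/d}/\delta)$ intervals of length $3\delta$. The points $s_J$ are $1/M$ apart, so each such interval contains $O(\delta M)$ of them. The lemma follows.
\end{proof}

We now group the intervals $J$ according to the dyadic range of $\lambda_J$. By~\eqref{eq:lambdarange} and Lemmas~\ref{lemma:onearc} and~\ref{lemma:minima},
\[
\#\mathcal X\ll B^{\epsilon}(BM)^{1/2}\max_{1/M\leq\eta\leq 1}\eta^{2/d-1/2}=B^{1/2+\epsilon}M^{\max\{1/2,\,1-2/d\}}.
\]
Taking $\mu$ sufficiently close to $9/(4d)$ gives $\#\mathcal X\ll B^{\theta_d+\epsilon}$. This proves Theorem~\ref{theo:surface}.

\section{Proof of Theorem~\ref{theo:general}: small solutions}\label{section:small}

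Multiplying $f$ and $c$ by a common denominator of the coefficients changes neither $\beta$ nor $E_f(X;c)$. We therefore assume from now on that $f\in\Z[x]$. Let $Y\geq X^{16/15}$ be a parameter. We write $E_{\mathrm{small}}$ and $E_{\mathrm{large}}$ for the numbers of $|t|\leq X$ which occur in a non-trivial solution of~\eqref{eq:main} with $\max\{|u|,|v|\}\leq Y$ and with $\max\{|u|,|v|\}>Y$, respectively. Thus
\begin{equation}\label{eq:split}
E_f(X;c)\leq E_{\mathrm{small}}+E_{\mathrm{large}}.
\end{equation}

\begin{lemma}[Rational lines on the surface]\label{lemma:lines}
Suppose that an integer solution $(t,u,v)$ of~\eqref{eq:main} lies on a rational line contained in the surface~\eqref{eq:main}. Then either the solution is trivial or $f(t)=c$.
\end{lemma}

\begin{proof}
We first note that
\begin{equation}\label{eq:constant}
\text{if $f(h\pm x)-f(x)$ is a constant polynomial, then it is zero.}
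\end{equation}
This is a special case of~\cite[Lemma 1.5]{McGrath}. With the plus sign, the coefficient of $x^{d-1}$ shows that $h=0$. With the minus sign, we evaluate at $x=h/2$.

Write the line as $(t,u,v)+\tau(p,q,r)$, where $(p,q,r)$ is a non-zero integer vector. Substituting into~\eqref{eq:main} and taking the coefficient of $\tau^d$ gives $p^d+q^d=r^d$. By Fermat's Last Theorem~\cite{Wiles} one of $p,q,r$ is zero, and the other two then have the same non-zero modulus.

If $p=0$, then $f(v+r\tau)-f(u+q\tau)=f(t)-c$ identically in $\tau$, and~\eqref{eq:constant} gives $f(t)=c$. If $q=0$, the same argument gives $f(u)=c$, and the solution is of type (i). If $r=0$, then $d$ is odd and $q=-p$, so that $f(x)+f(t+u-x)$ is constant. The coefficient of $x^{d-1}$ in this polynomial is $da_d(t+u-\beta)$. Hence $t+u=\beta$, and the solution is of type (ii).
\end{proof}

The polynomial $f(t)+f(u)-f(v)-c$ has leading form $a_d(t^d+u^d-v^d)$, which is non-singular. At most $d$ integers $t$ satisfy $f(t)=c$. Theorem~\ref{theo:surface} and Lemma~\ref{lemma:lines} therefore yield
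\begin{equation}\label{eq:small}
E_{\mathrm{small}}\ll Y^{\theta_d+\epsilon}.
\end{equation}

\section{Proof of Theorem~\ref{theo:general}: large solutions}\label{section:large}

Put
\begin{equation}\label{eq:H}
H=\max\{1,X^d/Y^{d-1}\},
\end{equation}
and note that $H\leq X^{13/15}$.

\begin{lemma}\label{lemma:cusps}
Every large solution with $|t|\leq X$ satisfies $v=u+h$, or else $d$ is even and it satisfies $v=h-u$, for some integer $h\ll H$.
\end{lemma}

\begin{proof}
Let $V=\max\{|u|,|v|\}>Y$. Equation~\eqref{eq:main} gives $v^d-u^d\ll X^d+V^{d-1}$. If $uv\geq 0$ or $d$ is odd, then $|v^d-u^d|\geq\frac12V^{d-1}|v-u|$. Otherwise $|v^d-u^d|\geq V^{d-1}|v+u|$. The lemma follows on dividing by $V^{d-1}$.
\end{proof}

In either case~\eqref{eq:main} becomes
\begin{equation}\label{eq:curve}
g(u)=f(t)-c,\qquad\text{where}\quad g(x)=f(h\pm x)-f(x).
\end{equation}
Since $X$ is large we have $|h|\leq X$. If $g$ is non-constant, then $u$ is a root of a non-zero integer polynomial whose coefficients are $O(X^d)$. Hence $|u|\leq X^{d+1}$, and we take $U=X^{d+1}$ in every application of Proposition~\ref{prop:box} below.

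\begin{lemma}\label{lemma:plus}
The number of $|t|\leq X$ which occur in a solution with $v-u\ll H$ is
\[
\ll X^\epsilon H\,(X/H)^{1/(d-1)}.
\]
\end{lemma}

\begin{proof}
Let $h=v-u$. If $h=0$ then $f(t)=c$, which gives $O(1)$ values of $t$. If $h\neq 0$, then $g(x)=f(x+h)-f(x)$ has degree $d-1$ and all its coefficients are divisible by $h$. Thus $t=t_0+|h|\tau$, where $0\leq t_0<|h|$, $h\mid f(t_0)-c$ and $|\tau|\leq 2X/|h|$.

Let $\nu(|h|)$ be the number of choices for $t_0$. For each of them, the polynomial $g(u)-f(t_0+|h|\tau)+c$ in $\tau$ and $u$ is irreducible by fact (a), and has degree $d-1$ in $u$. By Proposition~\ref{prop:box}, the number of $t$ arising from non-zero $h$ is
\begin{equation}\label{eq:sumh}
\ll X^\epsilon\sum_{1\leq h\ll H}\nu(h)\,(X/h)^{1/(d-1)}.
\end{equation}
For $K\geq 1$, the divisor bound gives
\[
\sum_{1\leq h\leq K}\nu(h)\leq dK+\sum_{\substack{0\leq t_0<K\\ f(t_0)\neq c}}\#\{h\geq 1:h\mid f(t_0)-c\}\ll K^{1+\epsilon}.
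\]
The lemma follows on splitting the sum in~\eqref{eq:sumh} into dyadic ranges.
\end{proof}

For solutions with $u+v=\beta$ the curve~\eqref{eq:curve} need not be of the shape covered by fact (a). We use the following substitute.

\begin{lemma}\label{lemma:nosection}
Let $d$ be even and $\beta\in\Z$, and suppose that $g(x)=f(\beta-x)-f(x)$ has degree $e\geq 2$. Then every irreducible factor of $g(u)-f(t)+c$ in $\Q[t,u]$ has degree at least two in $u$.
\end{lemma}

\begin{proof}
Since $g(\beta-x)=-g(x)$, the degree $e$ is odd, and so $e\geq 3$. As a polynomial in $u$, $g(u)-f(t)+c$ has constant leading coefficient. The same is true of its factors. Thus each irreducible factor involves $u$, and a factor of degree one in $u$ would give a polynomial $\chi\in\Q[t]$ with
\[
g(\chi(t))=f(t)-c.
\]
The degree of $\chi$ is $d/e$, which is even because $d$ is even and $e$ is odd. Consequently $\chi^*(t)=\chi(\beta-t)$ has the same degree and leading coefficient as $\chi$. We have
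\[
g(\chi^*(t))-g(\chi(t))=f(\beta-t)-f(t)=g(t),
\]
and in particular $\chi^*\neq\chi$. The left side is the product of $\chi^*-\chi$ and a polynomial of degree exactly $(e-1)\deg\chi$. Its degree is therefore at least $2(e-1)>e$, a contradiction.
\end{proof}

\begin{lemma}\label{lemma:minus}
Let $d$ be even. The number of $|t|\leq X$ which occur in a non-trivial solution with $u+v\ll H$ is
\[
\ll X^\epsilon\big(HX^{1/(d-1)}+X^{1/2}\big).
\]
\end{lemma}

\begin{proof}
Let $h=u+v$. The polynomial $g(x)=f(h-x)-f(x)$ has degree at most $d-1$, and its coefficient of $x^{d-1}$ is $-da_d(h-\beta)$. For each of the $O(H)$ values $h\neq\beta$, fact (a) and Proposition~\ref{prop:box} show that~\eqref{eq:curve} is soluble for $O(X^{1/(d-1)+\epsilon})$ integers $|t|\leq X$.

Now let $h=\beta$. If $g$ is constant then it vanishes by~\eqref{eq:constant}, and $f(t)=c$. If $g$ has degree one then the solution is trivial, of type (iii). Otherwise we apply Proposition~\ref{prop:box} to each irreducible factor of $g(u)-f(t)+c$. By Lemma~\ref{lemma:nosection}, this yields $O(X^{1/2+\epsilon})$ values of $t$.
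\end{proof}

\section{Final estimates}\label{section:final}

We combine~\eqref{eq:split} and~\eqref{eq:small} with Lemmas~\ref{lemma:cusps}, \ref{lemma:plus} and~\ref{lemma:minus}. When $d=3$, Lemma~\ref{lemma:minus} is not needed, and we find that
\[
E_f(X;c)\ll Y^{7/8+\epsilon}+X^\epsilon(HX)^{1/2}.
\]
We take $Y=X^{16/15}$. Then $H=X^{13/15}$ by~\eqref{eq:H}, and both terms are $O(X^{14/15+\epsilon})$.

When $d\geq 4$ we have $\theta_d\leq 25/32$ and $1/(d-1)\leq 1/3$, so that
\[
E_f(X;c)\ll Y^{25/32+\epsilon}+X^\epsilon\big(HX^{1/3}+X^{1/2}\big).
\]
Here we take $Y=X^{17/15}$, which gives $H=\max\{1,X^{(17-2d)/15}\}\leq X^{3/5}$. Hence
\[
E_f(X;c)\ll X^{85/96+\epsilon}+X^{14/15+\epsilon}\ll X^{14/15+\epsilon}.
\]
This proves Theorem~\ref{theo:general}, and with it Theorem~\ref{theo:main}.

\begin{thebibliography}{99}

\bibitem{Bloom} T.~F. Bloom, \emph{Erd\H{o}s Problem \#477} and the accompanying discussion, \url{https://www.erdosproblems.com/477}.

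\bibitem{BombieriPila} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem{Browning} T.~D. Browning, \emph{The polynomial sieve and equal sums of like polynomials}, Int. Math. Res. Not. (2015), 1987--2019.

\bibitem{BrowningHB} T.~D. Browning and D.~R. Heath-Brown, \emph{Plane curves in boxes and equal sums of two powers}, Math. Z. \textbf{251} (2005), 233--247.

\bibitem{CastilloDietmann} A. Castillo and R. Dietmann, \emph{On Hilbert's irreducibility theorem}, Acta Arith. \textbf{180} (2017), 1--14.

\bibitem{Davenport} H. Davenport, \emph{Cubic forms in sixteen variables}, Proc. Roy. Soc. London Ser. A \textbf{272} (1963), 285--303.

\bibitem{Elkies} N.~D. Elkies, \emph{Rational points near curves and small nonzero $|x^3-y^2|$ via lattice reduction}, Algorithmic Number Theory (Leiden, 2000), Lecture Notes in Comput. Sci. 1838, Springer, 2000, 33--63.

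\bibitem{ErdosGraham} P. Erd\H{o}s and R.~L. Graham, \emph{Old and new problems and results in combinatorial number theory}, Monographies de L'Enseignement Math\'ematique 28, Geneva, 1980.

\bibitem{HBthree} D.~R. Heath-Brown, \emph{Sums and differences of three $k$th powers}, J. Number Theory \textbf{129} (2009), 1579--1594.

\bibitem{HBsquarefree} D.~R. Heath-Brown, \emph{Square-free values of $n^2+1$}, Acta Arith. \textbf{155} (2012), 1--13.

\bibitem{Hooley} C. Hooley, \emph{On the representations of a number as the sum of four cubes. I}, Proc. London Math. Soc. (3) \textbf{36} (1978), 117--140.

\bibitem{Huxley} M.~N. Huxley, \emph{The rational points close to a curve}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{21} (1994), 357--375.

\bibitem{McGrath} O. McGrath, \emph{On the asymmetric additive energy of polynomials}, arXiv preprint, 2022.

\bibitem{Pila} J. Pila, \emph{Density of integral and rational points on varieties}, Ast\'erisque \textbf{228} (1995), 183--187.

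\bibitem{Salberger} P. Salberger, \emph{Counting rational points on projective varieties}, Proc. London Math. Soc. (3) \textbf{126} (2023), 1092--1133.

\bibitem{Sekanina} M. Sekanina, \emph{Notes on the factorisation of infinite cyclic groups} (Russian), Czechoslovak Math. J. \textbf{9} (1959), 485--495.

\bibitem{Wiles} A. Wiles, \emph{Modular elliptic curves and Fermat's Last Theorem}, Ann. of Math. (2) \textbf{141} (1995), 443--551.

\end{thebibliography}

\end{document}
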